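\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\title{\textbf{Wreath recursions and Kazhdan groups with a prescribed critical exponent}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Can}{\mathcal{C}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\FL}{{\rm F}L}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}

\begin{document}
\maketitle

\begin{abstract}
A group with property (T) has a fixed point in every isometric action on an $L^q$-space for $q$ below a critical exponent, which is larger than $2$. We show that every real number $p>2$ is such an exponent. More precisely, we construct an infinite finitely generated group that has a fixed point in every affine isometric action on an $L^q$-space for $1\leq q<p$, and acts properly on $\ell^q$ for all $q\geq p$. The group is generated by Thompson's group $V$ and one involution given by a wreath recursion.

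\vspace{0.1cm}\textit{2020 Mathematics Subject Classification}: 20F65, 22D55, 20E08, 46B85
\end{abstract}

\section{Introduction}

A group has \textit{property $\FL^q$}, $1\leq q<\infty$, if each of its actions by affine isometries on a real $L^q$-space has a fixed point. For countable groups, $\FL^2$ is Kazhdan's property (T). At the other extreme, an action is \textit{proper} if for every $\rho$ only finitely many group elements move the origin by at most $\rho$. The problem of finding the exponents at which a group passes from one behavior to the other goes back to Gromov \cite[\S6.$D_3$]{Gromov}.

Bader, Furman, Gelander, and Monod \cite{BFGM} proved that higher rank lattices have $\FL^q$ for all $1<q<\infty$. By an argument of Fisher and Margulis presented there, every Kazhdan group has $\FL^q$ for some $q>2$. Marrakchi and de la Salle \cite{MS} showed that the exponents $q$ for which a Kazhdan group $G$ has $\FL^q$ form an interval $[1,p_G)$, where $2<p_G\leq\infty$ (see \cite{LO} for $\ell^q$-spaces). They also showed that the exponents for which $G$ admits a proper action form a half-line, possibly empty.

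Finite values of the \textit{critical exponent} $p_G$ are known to come from negative curvature. Lattices in ${\rm Sp}(n,1)$ act properly on $L^q$ for $q>4n+2$ \cite{CTV}, and every hyperbolic group acts properly on $\ell^q$ for large $q$ \cite{Yu}. Dru\c{t}u and Mackay \cite{DM} used random groups to show that $p_G$ is unbounded among hyperbolic groups, and their lower bounds were improved in \cite{dLdlS}. The upper and lower bounds in these works do not match. This leaves two questions (see the introductions of \cite{CDH,DM}). Can the critical exponent be placed at any given number $p>2$? Can the group in addition act properly on $L^q$ for all $q\geq p$?

In this paper we answer both questions positively. For every real $p>2$ we construct an infinite finitely generated group $G_p$ that has $\FL^q$ for all $q<p$ (Theorem~\ref{thm_fixed}) and acts properly on $\ell^q$ for all $q\geq p$ (Theorem~\ref{thm_proper}). In particular, the properties $\FL^q$, $q\geq2$, are pairwise different for finitely generated groups, and infinite Kazhdan groups can act properly on $\ell^q$ with $q$ arbitrarily close to $2$.

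Our starting point is Bondarenko's model \cite{Bondarenko} of the iterated zig-zag and replacement products \cite{RVW}. In his model of the replacement product, the sections of one generator $s$ list words in all the generators, $s$ included. Permutations of the alphabet, which form an expander, select from this list. Thus finitely many generators repeat one gain in expansion on all levels of a tree. We use a recursion of this kind whose list contains the generators of Thompson's group $V$. Every generator is listed about $N$ times, and different generators are placed at distance about $m$ from each other. In an action on $L^q$, passing to the next level then multiplies displacements by $O(m/N^{1/q})$. On the other hand, a cocycle with values in $\ell^p$ can be adapted to the recursion at the cost $O(N^{1/p}/m)$. We use infinitely many such lists, with $N$ slightly smaller than $m^p$.

Several other ideas are borrowed. Conjugating a tuple of generators by an expanding symmetric group comes from Rozenman, Shalev, and Wigderson \cite{RSW}. Storing many elements at distant coordinates of one generator is the method of \cite{NN}. Lemma~\ref{lem_average} is a form of the martingale argument of Pisier, Ball, and Mendel and Naor \cite{Pisier,Ball,MN}. Our cocycle is a weighted version of Farley's cocycle for $V$ \cite{Farley}. For other Kazhdan groups containing $V$ see \cite{FSS}.

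\section{Affine actions on $L^q$-spaces}

All actions on Banach spaces in this paper are by affine isometries.

\vspace{0.2cm}\textbf{Fixed points.} An action on an $L^q$-space has a fixed point if and only if its orbits are bounded \cite{BFGM,BGM}. By \cite[Theorem~1]{MS}, a group with an unbounded action on an $L^q$-space has one on an $L^{q'}$-space for every $q'\geq q$. So it will suffice to find fixed points for $q\geq2$, and we assume $q\geq 2$ in this section.

Suppose that a subgroup $H$ of the acting group has a nonempty set $F$ of fixed points, and let $v$ be the point of $F$ nearest to a given point $o$. Then
\begin{equation}\label{eqn_compression}
to=o \ \mbox{ and } \ tHt^{-1}\subset H \quad\Longrightarrow\quad tv=v.
\end{equation}
Indeed, $F\subset tF$, and $tv$ is the unique point of the closed convex set $tF$ nearest to $o$. The point $v\in tF$ is at the same distance from $o$.

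\vspace{0.2cm}\textbf{Symmetric groups as expanders.} Kassabov \cite{Kassabov} proved that the groups $\Sym(N)$ have generating sets of bounded size for which the lazy random walk operators have norm at most $1-\varepsilon$ on the functions of mean zero in $\ell^2(\Sym(N))$. Here $\varepsilon>0$ does not depend on $N$.

\begin{lemma}\label{lem_sym}
There is a number $L$ such that every group $\Sym(N)$ contains elements $a_1,\ldots,a_L$ of order at most two with the following property. For every action of $\Sym(N)$ on an $L^q$-space, every point $v$, and every $\pi\in\Sym(N)$,
\[
\|\pi v-v\|\leq C_q\max_l\|a_lv-v\|,
\]
where $C_q$ depends only on $q$.
\end{lemma}
\begin{proof}
Write each of Kassabov's generators as a product of two elements of order at most two, and let the $a_l$ be these factors. Let $T$ be the lazy random walk operator and $P$ the projection onto constants. The operator $T^n-P$ has norm at most $(1-\varepsilon)^n$ on $\ell^2$ and at most $2$ on $\ell^\infty$. By interpolation and Fubini's theorem, its norm on $\ell^q(\Sym(N);L^q)$ is at most $2(1-\varepsilon)^{2n/q}$. Apply the identity $f-Pf=\sum_{n\geq0}(T^n-P)(f-Tf)$ to $f(\pi)=\pi v$. At every $\pi$, the norm of $f-Tf$ is at most $2\max_l\|a_lv-v\|$, and the norm of $f-Pf$ is the distance from $v$ to the barycenter of its orbit. The barycenter is a fixed point, and the claim follows.
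\end{proof}

\textbf{Averaging over many factors.} The gain $N^{1/q}$ comes from the next statement.

\begin{lemma}\label{lem_average}
Let $S_1,\ldots,S_N$ be sets of at most $k$ affine isometries of an $L^q$-space, each containing the identity. Suppose that $\|t_1\ldots t_Nv-v\|\leq D$ for all $t_i\in S_i$. Then there are an index $i$ and a point $v'$ such that $\|v'-v\|\leq D$ and $\|tv'-v'\|\leq4(k/N)^{1/q}D$ for all $t\in S_i$.
\end{lemma}
\begin{proof}
Clarkson's inequality gives $\|y+\xi/2\|^q+\|\xi/2\|^q\leq(\|y\|^q+\|y+\xi\|^q)/2$. For a random vector $\xi$ of mean zero, Jensen's inequality then yields
\begin{equation}\label{eqn_clarkson}
\mathbb{E}\|y+\xi\|^q\geq\|y\|^q+2^{1-q}\,\mathbb{E}\|\xi\|^q.
\end{equation}
Choose $t_i\in S_i$ uniformly and independently, and put $v_i=\mathbb{E}\,t_{i+1}\ldots t_Nv$. Then $\|v_i-v\|\leq D$. The vectors $t_1\ldots t_iv_i-v$ form a martingale bounded by $D$, whose increments have norms $\|t_iv_i-v_{i-1}\|$. By (\ref{eqn_clarkson}), $\mathbb{E}\|t_iv_i-v_{i-1}\|^q\leq2^{q-1}D^q/N$ for some $i$. Hence $\|tv_i-v_{i-1}\|\leq2(k/N)^{1/q}D$ for every $t\in S_i$, including the identity. Take $v'=v_i$.
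\end{proof}

\section{Thompson's group and a wreath recursion}

Let $\Can$ be the Cantor set of infinite sequences over $\{0,1\}$. For a finite word $w$, we have the \textit{cylinder} $w\Can$ and the \textit{prefix map} $\iota_w(\xi)=w\xi$. For a homeomorphism $g$ of $\Can$, let $w*g$ be the homeomorphism that sends $w\xi$ to $wg(\xi)$ and is trivial outside $w\Can$. We use left actions. A \textit{run} in a word is a maximal block of equal letters.

\vspace{0.2cm}\textbf{Thompson's group.} The group $V$ consists of the homeomorphisms $u_i\xi\mapsto u_i'\xi$, where $(u_i\Can)$ and $(u_i'\Can)$ are finite partitions of $\Can$. It is finitely generated and simple \cite{CFP}, so it is generated by a finite set $\Sigma$ of involutions. For a clopen set $U$, let $V(U)$ be the subgroup of elements trivial outside $U$. It acts transitively on the nonempty proper clopen subsets of $U$.

Put $A_1=0\Can$, $A_2=10\Can$, $A_3=11\Can$. Then \textit{every $g\in V$ is a product of five elements of the groups $V(A_i\cup A_j)$}. To see this, choose $A_j$ not contained in $g(A_1)$, and let $A_k,A_l$ be the two other sets. An element of $V(A_j\cup A_l)$ moves $g(A_1)$ onto a proper subset of $A_j\cup A_k$. A second factor moves this set onto $A_j$, and a third one onto $A_1$. What remains lies in $V(A_1)V(A_2\cup A_3)$.

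For $g\in\Sigma$, let $\Omega_g$ be the set of words $w$ such that $g\iota_w$ is a prefix map. We write $g\iota_w=\iota_{gw}$, so that $g$ acts on $\Omega_g$ as an involution. Fix an integer $c\geq2$ with two properties: each $\Omega_g$ contains all words of length at least $c$, and $gw$ is always obtained from $w$ by replacing a prefix of length at most $c$ by a word of length at most $c$.

\vspace{0.2cm}\textbf{Parameters.} Fix $p>2$. Put $r=|\Sigma|+1$, $R=r+L$, and $\eta=\bigl(2^{c+1}(4R+4)c^p\bigr)^{-1}$. For $j\geq1$ put
\[
K_j=2^j,\qquad m_j=2^{(j+j_0)^2},\qquad d_j=2\lfloor 2^{-j-1}\eta\, m_j^{p-1}\rfloor,\qquad N_j=m_jd_j/K_j,
\]
where $j_0$ is so large that $m_1>4c$, $m_{j+1}\geq(4R+4)m_j$, and $d_j\geq2$ for all $j$. Then $K_j$ divides $m_j$, and
\begin{equation}\label{eqn_parameters}
\sum_{j\geq1}d_jm_j^{1-p}\leq\eta,\qquad\qquad \lim_{j\to\infty}m_jN_j^{-1/q}=0\ \mbox{ for every } q<p.
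\end{equation}

\vspace{0.2cm}\textbf{The recursion.} For $j\geq1$ and $0\leq k\leq R$ consider the set of $N_j$ words
\[
T_{j,k}=\{1^n0^i10 \ :\ (4k+1)m_j\leq n<(4k+2)m_j,\ \ K_j\mbox{ divides }n,\ \ 1\leq i\leq d_j\}.
\]
Let $H_{j,k}\subset T_{j,k}$ be the half given by $i\leq d_j/2$. The cylinders of all these words are disjoint. We regard $\Sym(T_{j,k})$ as the subgroup of $V$ that permutes the corresponding prefixes.

Let $x\in V(1\Can)$ be given by $100\xi\mapsto10\xi$, $101\xi\mapsto110\xi$, $11\xi\mapsto111\xi$. Then $x^{4km_j}$ carries $T_{j,0}$ to $T_{j,k}$. Take elements $a_{j,1},\ldots,a_{j,L}\in\Sym(T_{j,0})$ as in Lemma~\ref{lem_sym}. Let $b_{j,l}\in\Sym(T_{j,r+l})$ be the conjugate of $a_{j,l}$ by $x^{4(r+l)m_j}$. Write $\Sigma=\{g_1,\ldots,g_{r-1}\}$, and define $g_r=s$ by the recursion
\begin{equation}\label{eqn_recursion}
s=\prod_{j\geq1}\Bigl(\ \prod_{k=1}^{r}\ \prod_{\tau\in H_{j,k}}\tau*g_k\Bigr)\ b_{j,1}\ldots b_{j,L}.
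\end{equation}
The factors have disjoint supports, which accumulate only at $1^\infty$. As a function of $g_r$, the right-hand side is a contraction of the complete space of continuous involutions of $\Can$ with the uniform metric. So (\ref{eqn_recursion}) defines a unique involution $s$. The words in $T_{j,k}$ with $k\geq1$ will be called \textit{active}; $s$ is trivial outside their cylinders.

Let $G_p$ be the group generated by $S=\Sigma\cup\{s\}$. It contains $V$ and hence is infinite. For every word $w$ choose $y_w\in V$ with $y_w\iota_1=\iota_{w1}$. Since $s$ is trivial outside $1\Can$, we have $w*s=y_wsy_w^{-1}$. Therefore $g\mapsto w*g$ is an endomorphism of $G_p$.

\section{Fixed points below the exponent $p$}

Fix $2\leq q<p$. For an action of $G_p$ on an $L^q$-space put
\[
\delta_w(v)=\max_{g\in S}\|(w*g)v-v\|,
\]
and write $\delta(v)$ when $w$ is empty.

\begin{lemma}\label{lem_step}
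There are a finite set of words $T$ and a constant $M$ with the following property. For every action of $G_p$ on an $L^q$-space and every point $v$, there are $\tau\in T$ and a point $v'$ such that $\|v'-v\|\leq M\delta(v)$ and $\delta_\tau(v')\leq\delta(v)/2$.
\end{lemma}
\begin{proof}
Take a large $j$ and write $m=m_j$, $N=N_j$, $T=T_{j,0}$, $H=H_{j,0}$. The implied constants below depend on $G_p$ and $q$, but not on $j$.

We first bound the displacement of permutations. For $\pi\in\Sym(T)$ put $\widehat{\pi}=\pi\cdot(0*\pi)$; this is a homomorphism into $V$. Put $y=x\cdot(0*x)$. For $n\geq2$, let $e_n\in V$ exchange the prefixes $1^n$ and $01^n$. The element $e_n=y^{n-2}e_2y^{2-n}$ has word length $O(n)$. Let $k=r+l$. The involution $e=e_{(4k+1)m}e_{(4k+2)m}$ exchanges the prefixes $1^n0$ and $01^n0$ for $(4k+1)m\leq n<(4k+2)m$, and fixes all other points. Hence $sese=b_{j,l}\cdot(0*b_{j,l})$, and
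\[
\widehat{a}_{j,l}=y^{-4km}\,sese\,y^{4km}
\]
has word length $O(m)$. By Lemma~\ref{lem_sym}, every $\widehat{\pi}$ moves $v$ by $O(m)\delta(v)$.

Next we use permutations to select sections of $s$. For $I\subset T$ write $I*g=\prod_{\tau\in I}\tau*g$. Let $1\leq k\leq r$. The involution $s_k=x^{-4km}sx^{4km}$ is trivial on $0\Can$ and agrees with $H*g_k$ on the cylinders of $T$. Therefore
\[
s_k\,\widehat{\pi}s_k\widehat{\pi}^{-1}=(H\bigtriangleup\pi H)*g_k.
\]
The size of $H\bigtriangleup\pi H$ takes every even value from $0$ to $N$. After one more conjugation by a permutation, we see that $I*g_k$ moves $v$ by $O(m)\delta(v)$ whenever $|I|$ is even. The word $1^m010$ belongs to $T$, and $(1^m010)*g_k=x^{m-2}(11010*g_k)x^{2-m}$ has length $O(m)$. So the same estimate holds for all $I\subset T$.

A product $\prod_{\tau\in T}\tau*t_\tau$ with $t_\tau\in S\cup\{1\}$ is a product of $r$ elements of the form $I*g_k$. It therefore moves $v$ by at most $Cm\delta(v)$, with $C$ independent of $j$. Lemma~\ref{lem_average} gives $\tau\in T$ and $v'$ with
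\[
\|v'-v\|\leq Cm\delta(v),\qquad \delta_\tau(v')\leq4C(r+1)^{1/q}\,mN^{-1/q}\,\delta(v).
\]
By (\ref{eqn_parameters}), the last coefficient is at most $1/2$ for large $j$.
\end{proof}

\begin{theorem}\label{thm_fixed}
The group $G_p$ has property $\FL^q$ for all $1\leq q<p$. In particular, it has Kazhdan's property (T).
\end{theorem}
\begin{proof}
We may assume $q\geq2$. Take an action on an $L^q$-space and a point $v_0$, and let $w_0$ be the empty word. Given $v_n$ and $w_n$, apply Lemma~\ref{lem_step} to the point $v_n$ and to the action composed with the endomorphism $g\mapsto w_n*g$. We get points $v_n$ and words $w_{n+1}=w_n\tau_n$, $\tau_n\in T$, such that
\[
\delta_{w_n}(v_n)\leq2^{-n}\delta(v_0),\qquad\|v_{n+1}-v_n\|\leq2^{-n}M\delta(v_0).
\]

Define $t_n\in V$ by $t_0=1$ and $t_{n+1}=(w_n*y_{\tau_n})t_n$. By induction $t_n\iota_1=\iota_{w_n1}$, and hence $t_n(1*g)t_n^{-1}=w_n*(1*g)$ for all $g\in G_p$. The elements $y_\tau$, $\tau\in T$, have bounded word length, so
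\[
\|t_{n+1}^{-1}v_{n+1}-t_n^{-1}v_n\|=\|v_{n+1}-(w_n*y_{\tau_n})v_n\|=O(2^{-n}).
\]
Thus the points $t_n^{-1}v_n$ converge. The element $1*g$ moves $t_n^{-1}v_n$ by at most its word length times $\delta_{w_n}(v_n)$. Therefore the limit is fixed by the subgroup $1*G_p$.

In particular, $V(1\Can)$ has bounded orbits, and so do its conjugates $V(A_i\cup A_j)$. Every element of $V$ is a product of five elements of these groups. So $V$ has bounded orbits and fixes a point $o$.

Let $v$ be the fixed point of $1*G_p$ nearest to $o$. By (\ref{eqn_compression}), it is fixed by $V(0\Can)$, by $V(1\Can)$, and by every $t\in V$ with $t\iota_1=\iota_{10}$ or $t\iota_1=\iota_{11}$. These elements $t$ conjugate $V(0\Can)$ to $V(A_1\cup A_3)$ and $V(A_1\cup A_2)$ respectively. Hence $v$ is fixed by $V$. It is also fixed by $1*s$, which is conjugate to $s$ by an element of $V$. So $v$ is fixed by $G_p$.
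\end{proof}

\section{A proper action on $\ell^p$}

We will construct a $G_p$-set $\mathcal{Z}$ and a function $h$ on $\mathcal{Z}$ such that $gh-h\in\ell^p(\mathcal{Z})$ for all $g\in G_p$. Then $g\cdot f=gf+(gh-h)$ defines an action on $\ell^q(\mathcal{Z})$ for every $q\geq p$.

\vspace{0.2cm}\textbf{Frames.} A \textit{chart} is a homeomorphism of $\Can$ onto a clopen subset of $\Can$. A \textit{frame} is a pair $(j,Z)$, where $j\geq0$ is an integer and $Z$ is a finite nonempty set of charts with a common image, the \textit{range} of the frame. A frame \textit{lies in} a cylinder if its range does; this happens for only finitely many cylinders. Let $\mathcal{Z}$ be the set of all frames. Every chart acts on $\mathcal{Z}$ injectively by left composition, and on functions on $\mathcal{Z}$ by push-forward. We write $[z]$ for the indicator function of a frame $z$.

Put $z_0=(0,\{{\rm id}\})$. For $j\geq1$, let $s^{(j)}$ agree with $s$ on $1^{m_j}\Can$ and be trivial elsewhere. The involutions $x^{-a}s^{(j)}x^a$, $0\leq a<K_j$, are supported in $1^{m_j}\Can$. The $a$-th of them moves only points $1^n0\xi$ with $n\equiv-a\pmod{K_j}$. Hence they commute and generate a finite group $D_j$. Put $z_j=(j,D_j\iota_{1^{m_j}})$. This frame has range $1^{m_j}\Can$. Since $\iota_{1^a}z_j=x^az_j$, we get
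\begin{equation}\label{eqn_frames}
s\,\iota_{1^a}z_j=\iota_{1^a}z_j\qquad\mbox{for } 0\leq a<K_j.
\end{equation}

\vspace{0.2cm}\textbf{Weights.} Suppose that the last two runs of a word $w$ are $1^n0^i$, where
\[
n=(4k+t)m_j,\qquad 1\leq k\leq R,\qquad -1/2\leq t<7/2,\qquad 1\leq i\leq d_j.
\]
The numbers $j,k,t$ are determined by $n$. We put
\[
\theta(w)=\tfrac12\max\{0,\min\{t,1,3-t\}\},\qquad\gamma(w)=g_k,
\]
where $g_k=1$ for $k>r$. For all other words put $\theta(w)=0$ and $\gamma(w)=1$. A word $w10$ with $\theta(w)>0$ is called \textit{marked}. A marked word ends with $010$ and is longer than $4m_1$. If $w10$ is active, then $\theta(w)=1/2$, and no proper prefix of $w10$ is marked.

Put $\omega_0(w)=0$ if $w$ ends with $1$, and $\omega_0(w)=1-2\theta(w)$ otherwise. For $j\geq1$ put
\[
\omega_j(w)=\max\{0,\min\{a,K_j-a\}\}/K_j,
\]
where $a\geq0$ is the number of consecutive ones at the end of $w$. These definitions imply that if a word $u$ ends with $010$, then
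\begin{equation}\label{eqn_context}
\theta(uw)=\theta(w),\quad\gamma(uw)=\gamma(w),\quad\omega_j(uw)=\omega_j(w)\qquad\mbox{for all $w$ and $j\geq0$}.
\end{equation}
The first approximation to $h$ is the function
\[
h_0=\sum_{j\geq0}\sum_w\omega_j(w)[\iota_wz_j].
\]

\begin{lemma}\label{lem_weights}
Let $g\in\Sigma$ and $E_g=\{w\in\Omega_g:\theta(gw)\neq\theta(w)\}$.
\begin{enumerate}
\item If $\theta(w)>0$, then $\gamma(gw)=\gamma(w)$.
\item The cylinders $w10\Can$, $w\in E_g$, are disjoint, and $\sum_{w\in E_g}|\theta(gw)-\theta(w)|^p\leq2^{-p}$.
\item $gh_0-h_0\in\ell^p(\mathcal{Z})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta(w)>0$, and let $j$ be the index in the definition of $\theta(w)$. Either $gw$ has the same last two runs as $w$, or
\begin{equation}\label{eqn_exceptional}
w=u1^n0^i,\quad gw=u'1^n0^i,\qquad |u|,|u'|\leq c<n\leq(4R+4)m_j,\quad 1\leq i\leq d_j.
\end{equation}
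In the second case the length of the last run of ones changes by at most $c<m_j/2$. This proves the first item and shows that $|\theta(gw)-\theta(w)|\leq c/(2m_j)$.

Condition (\ref{eqn_exceptional}) is symmetric in $w$ and $gw$, so every $w\in E_g$ satisfies it for some $j$. The letter of $w$ in position $c+1$ belongs to its last run of ones. Hence $w$ can be recovered from any point of $w10\Can$, and the cylinders are disjoint. By (\ref{eqn_parameters}), the sum in the second item is at most
\[
\sum_{j\geq1}2^{c+1}(4R+4)m_jd_j\Bigl(\frac{c}{2m_j}\Bigr)^p\leq2^{-p}.
\]

For the third item we treat each $j$ separately. For all but finitely many $w$ we have $|\omega_0(gw)-\omega_0(w)|=2|\theta(gw)-\theta(w)|$. So the contribution of $j=0$ to $\|gh_0-h_0\|_p^p$ is finite. Let $j\geq1$. The words outside $\Omega_g$ are shorter than $c$ and have weight at most $c/K_j$. For $w\in\Omega_g$ we have $|\omega_j(gw)-\omega_j(w)|\leq c/K_j$, and this difference vanishes unless $w=u1^a$ with $|u|\leq c$ and $a\leq K_j$. So the contribution of $j$ is $O(K_j^{1-p})$, which is summable.
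\end{proof}

\textbf{Correction of the cocycle.} The function $sh_0-h_0$ contains infinitely many copies of $gh_0-h_0$ for every $g\in S$. To remove them, we arrange that $h$ looks like the $g$-invariant function $(h+gh)/2$ wherever $s$ has the section $g$. The weight $\theta$ provides a slow transition between these places.

Put $\beta_1=0$ and $\beta_s=[sz_0]-[z_0]$. Define $\beta_g\in\ell^p(\mathcal{Z})$ for $g\in\Sigma$ by the system
\begin{equation}\label{eqn_system}
\beta_g=gh_0-h_0+\sum_{w\in E_g}\bigl(\theta(gw)-\theta(w)\bigr)\,\iota_{w10}\beta_{\gamma(w)},\qquad g\in\Sigma.
\end{equation}
By Lemma~\ref{lem_weights}, the right-hand side is a contraction with ratio $1/2$ for the norm $\max_{g\in\Sigma}\|\beta_g\|_p$. So the system has a unique solution. Put
\begin{equation}\label{eqn_h}
h=h_0+\sum_w\theta(w)\,\iota_{w10}\beta_{\gamma(w)}.
\end{equation}
This sum is finite at every frame, and $h=h_0$ at the frames that do not lie in the cylinder of a marked word. If $u=w10$ is a marked word with no marked proper prefix, then (\ref{eqn_context}) gives
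\begin{equation}\label{eqn_restriction}
h(\iota_uz)=h(z)+\theta(w)\beta_{\gamma(w)}(z)\qquad\mbox{for all } z\in\mathcal{Z}.
\end{equation}

\begin{lemma}\label{lem_h}
The function $h$ has the following properties.
\begin{enumerate}
\item $gh-h=\beta_g$ for all $g\in S$.
\item There is a finite set of charts $\mathcal{N}$ such that $h$ is supported on frames of the form $\iota_w\nu z_j$ with $\nu\in\mathcal{N}$.
\item $h(\iota_wz_j)\geq\omega_j(w)/2$ for all words $w$ and all $j\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. For $g\in\Sigma$, apply $g$ to (\ref{eqn_h}) and substitute $gw$ for $w$ in the sum. By the first item of Lemma~\ref{lem_weights}, $gh-h$ is the right-hand side of (\ref{eqn_system}).

Now consider $s$, and first look at the terms of $h$ that do not lie in active cylinders. Those with range disjoint from all active cylinders are fixed by $s$. The others are terms $\omega_j(w)[\iota_wz_j]$ of $h_0$ whose range properly contains an active cylinder. For $j\geq1$ this forces $w=1^a$, and the term is either zero or fixed by (\ref{eqn_frames}). For $j=0$ the word $w$ is a proper prefix of an active word. If it is nonempty, then it ends with $1$ or has $\theta(w)=1/2$, so $\omega_0(w)=0$. The empty word contributes $\beta_s$ to $sh-h$.

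By (\ref{eqn_restriction}), the part of $h$ in the cylinder of an active word $\tau\in T_{j,k}$ is $\iota_\tau(h+\beta_{g_k}/2)$. For $k>r$ these parts are $\iota_\tau h$, and $s$ permutes them. For $k<r$ they are $\iota_\tau(h+g_kh)/2$, and $s$ fixes them. For $k=r$, put $f=sh-h-\beta_s$. Since $s\beta_s=-\beta_s$, we have $(s-1)(h+\beta_s/2)=f$. Altogether,
\[
f=\sum_{j\geq1}\ \sum_{\tau\in H_{j,r}}\iota_\tau f.
\]
Iterating this identity, we see that a frame in the support of $f$ would lie in arbitrarily small cylinders. Hence $f=0$.

2. Let $\mathcal{N}$ consist of ${\rm id}$, $s$, and the charts $g\iota_u$ with $g\in\Sigma$ and $|u|<c$. The set of frames $\iota_w\nu z_j$ is invariant under prefix maps and supports $h_0$, $\beta_s$, and $gh_0$ for $g\in\Sigma$. Therefore it supports the solution of (\ref{eqn_system}), and hence $h$.

3. We use induction on the length of $w$. If $w$ has no marked prefix, then $h(\iota_wz_j)=\omega_j(w)$. Otherwise write $w=uw'$, where $u$ is the shortest marked prefix, and put $z=\iota_{w'}z_j$. Then $\omega_j(w)=\omega_j(w')$. By (\ref{eqn_restriction}) and the first item,
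\[
h(\iota_wz_j)=h(z)+t\beta_g(z)=(1-t)h(z)+t\,h(gz)
\]
for some $0<t\leq1/2$ and $g\in S\cup\{1\}$.

Let $g\in\{1,s\}$. If $z\neq z_0$, then $\beta_g(z)\geq0$ and the induction hypothesis applies. If $z=z_0$, then $h(z)=1$ and the value above is at least $1/2$.

Let $g\in\Sigma$. If $w'$ has a marked prefix, then $g$ does not change the final letters $010$ of this prefix or anything after them. So $\omega_j(gw')=\omega_j(w')$ by (\ref{eqn_context}). Both $w'$ and $gw'$ are shorter than $w$, and the induction hypothesis applies to both terms.

If $w'$ has no marked prefix, then $h(z)=\omega_j(w')$, and it is enough to check that $h(gz)\geq0$. For $w'\in\Omega_g$ this holds by induction. Otherwise $|w'|<c$, and the range of $gz$ contains the point $g(w'1^\infty)=u'1^\infty$ with $|u'|\leq2c$. This point has no marked prefix, so $h(gz)=h_0(gz)\geq0$.
\end{proof}

\begin{theorem}\label{thm_proper}
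The group $G_p$ admits a proper affine isometric action on $\ell^q$ for every $p\leq q<\infty$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem_h}, $gh-h\in\ell^p(\mathcal{Z})\subset\ell^q(\mathcal{Z})$ for all $g\in G_p$. We may replace $\mathcal{Z}$ by a countable $G_p$-invariant set containing the support of $h$. Fix $\rho>0$. We have to show that only finitely many $g$ satisfy $\|gh-h\|_q\leq\rho$.

Call a frame $\iota_wz_j$ \textit{heavy} if $\omega_j(w)\geq1/2$. Its range is a cylinder, and $h\geq1/4$ on heavy frames. Every point $\xi\in\Can$ belongs to the ranges of infinitely many heavy frames. Indeed, there are three cases.
\begin{enumerate}
\item If $\xi=w1^\infty$, where $w$ does not end with $1$, take the frames $\iota_{w1^{K_j/2}}z_j$, $j\geq1$.
\item If $\xi$ ends with $0^\infty$, take $\iota_wz_0$ for all sufficiently long prefixes $w$ of $\xi$.
\item Otherwise $\xi$ has infinitely many prefixes $w1^n0$, where $n\geq1$ and $w$ does not end with $1$. If $\theta(w1^n0)=0$, take $\iota_{w1^n0}z_0$. If not, then $n>4m_1$, and we take $\iota_{w1}z_1$.
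\end{enumerate}
By compactness, there is a finite set $F$ of heavy frames whose ranges cover every point more than $(4\rho)^q$ times.

Let $\|gh-h\|_q\leq\rho$. At most $(4\rho)^q$ heavy frames $z$ have $h(gz)=0$. Hence the ranges of the frames $z\in F$ with $h(gz)\neq0$ cover $\Can$. Two cylinders are either nested or disjoint, so the ranges of some of these frames $z^{(1)},\ldots,z^{(n)}$ form a partition of $\Can$. By Lemma~\ref{lem_h},
\[
gz^{(i)}=\iota_{w_i}\nu_iz_{j_i},\qquad\nu_i\in\mathcal{N},
\]
where $j_i$ is the first coordinate of $z^{(i)}$. There are finitely many possibilities for the frames $z^{(i)}$ and $\nu_iz_{j_i}$.

Split the range of each $\nu_iz_{j_i}$ into finitely many cylinders and apply $\iota_{w_i}$. We get a partition of $\Can$ into at most $B$ cylinders, with $B$ independent of $g$. The words of such a partition are shorter than $B$, so $|w_i|<B$. Thus there are finitely many possibilities for the frames $gz^{(i)}$. A frame contains finitely many charts, and the restriction of $g$ to the range of $z^{(i)}$ is determined by the image of one chart. So there are finitely many possibilities for $g$.
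\end{proof}

A proper action of an infinite group has no fixed points. Together with the restrictions recalled in the introduction, we get the following statement.

\begin{corollary}
The critical exponents of finitely generated Kazhdan groups are precisely the elements of $(2,\infty]$. Moreover, for any $2<p\leq p'\leq\infty$ there is a finitely generated group that has $\FL^q$ if and only if $q<p$, and acts properly on an $L^q$-space if and only if $q\geq p'$.
\end{corollary}
\begin{proof}
Put $G_\infty={\rm SL}_3(\mathbb{Z})$, which has $\FL^q$ for all $q$ \cite{BFGM,BGM}, and take $G_p\times G_{p'}$. For $q<p$ both factors have bounded orbits, and hence so does the product. For $q\geq p$ the product acts without fixed points through its first factor. For $q<p'$ the infinite second factor always fixes a point, so no action is proper. For $q\geq p'$ the product acts properly on $\ell^q\oplus\ell^q$.
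\end{proof}

For a fixed $q$, every finitely generated group with $\FL^q$ is a quotient of a finitely presented group with $\FL^q$ (see \cite{Stalder}). Applying this to $G_p$, we get the next statement.

\begin{corollary}
For all $2\leq q<p<\infty$ there is a finitely presented group that has $\FL^q$ but not $\FL^p$. In particular, the critical exponents of finitely presented Kazhdan groups are dense in $(2,\infty)$.
\end{corollary}

\vspace{0.2cm}\textbf{Questions.} Which countably many numbers are critical exponents of finitely presented groups, or of hyperbolic groups? Is there an infinite hyperbolic Kazhdan group that acts properly on $L^q$ for a given $q>2$? Does $G_p$ have a fixed point in every affine isometric action on a uniformly convex Banach space of cotype less than $p$?

\begin{thebibliography}{99}
\small

\bibitem{BFGM} U.~Bader, A.~Furman, T.~Gelander, N.~Monod, Property (T) and rigidity for actions on Banach spaces, \textit{Acta Math.} 198 (2007), 57--105.

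\bibitem{BGM} U.~Bader, T.~Gelander, N.~Monod, A fixed point theorem for $L^1$ spaces, \textit{Invent. Math.} 189 (2012), 143--148.

\bibitem{Ball} K.~Ball, Markov chains, Riesz transforms and Lipschitz maps, \textit{Geom. Funct. Anal.} 2 (1992), 137--172.

\bibitem{Bondarenko} I.~Bondarenko, Self-similar groups and the zig-zag and replacement products of graphs, arXiv preprint, 2014.

\bibitem{CFP} J.~W.~Cannon, W.~J.~Floyd, W.~R.~Parry, Introductory notes on Richard Thompson's groups, \textit{Enseign. Math.} 42 (1996), 215--256.

\bibitem{CDH} I.~Chatterji, C.~Dru\c{t}u, F.~Haglund, Kazhdan and Haagerup properties from the median viewpoint, \textit{Adv. Math.} 225 (2010), 882--921.

\bibitem{CTV} Y.~de Cornulier, R.~Tessera, A.~Valette, Isometric group actions on Banach spaces and representations vanishing at infinity, \textit{Transform. Groups} 13 (2008), 125--147.

\bibitem{DM} C.~Dru\c{t}u, J.~M.~Mackay, Random groups, random graphs and eigenvalues of $p$-Laplacians, \textit{Adv. Math.} 341 (2019), 188--254.

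\bibitem{Farley} D.~S.~Farley, Proper isometric actions of Thompson's groups on Hilbert space, \textit{Int. Math. Res. Not.} 2003, no.~45, 2409--2414.

\bibitem{FSS} F.~Fournier-Facio, R.~Sauer, E.~Schesler, Higher Brin--Thompson groups are Kazhdan, arXiv:2610.09524.

\bibitem{Gromov} M.~Gromov, Asymptotic invariants of infinite groups, in \textit{Geometric group theory, Vol.~2}, Cambridge Univ. Press, 1993.

\bibitem{Kassabov} M.~Kassabov, Symmetric groups and expander graphs, \textit{Invent. Math.} 170 (2007), 327--354.

\bibitem{dLdlS} T.~de Laat, M.~de la Salle, Banach space actions and $L^2$-spectral gap, \textit{Anal. PDE} 14 (2021), 45--76.

\bibitem{LO} O.~Lavy, B.~Olivier, Fixed-point spectrum for group actions by affine isometries on $L_p$-spaces, arXiv:1410.0227.

\bibitem{MS} A.~Marrakchi, M.~de la Salle, Isometric actions on $L_p$-spaces: dependence on the value of $p$, \textit{Compos. Math.} 159 (2023), 1300--1313.

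\bibitem{MN} M.~Mendel, A.~Naor, Nonlinear spectral calculus and super-expanders, \textit{Publ. Math. IH\'ES} 119 (2014), 1--95.

\bibitem{NN} B.~H.~Neumann, H.~Neumann, Embedding theorems for groups, \textit{J. London Math. Soc.} 34 (1959), 465--479.

\bibitem{Pisier} G.~Pisier, Martingales with values in uniformly convex spaces, \textit{Israel J. Math.} 20 (1975), 326--350.

\bibitem{RVW} O.~Reingold, S.~Vadhan, A.~Wigderson, Entropy waves, the zig-zag graph product, and new constant-degree expanders, \textit{Ann. of Math.} 155 (2002), 157--187.

\bibitem{RSW} E.~Rozenman, A.~Shalev, A.~Wigderson, Iterative construction of Cayley expander graphs, \textit{Theory Comput.} 2 (2006), 91--120.

\bibitem{Stalder} Y.~Stalder, Fixed point properties in the space of marked groups, in \textit{Limits of graphs in group theory and computer science}, EPFL Press, 2009.

\bibitem{Yu} G.~Yu, Hyperbolic groups admit proper affine isometric actions on $l^p$-spaces, \textit{Geom. Funct. Anal.} 15 (2005), 1144--1151.

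\end{thebibliography}

\end{document}
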